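\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Pmk}{\mathcal{P}^-_{k}}
\newcommand{\Ppk}{\mathcal{P}^+_{k}}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\SH}{{\rm SH}_k}
\newcommand{\W}{\mathbf W}
\newcommand{\capk}{{\rm cap}_k}
\newcommand{\df}{{\rm def}}
\newcommand{\tr}{{\rm Tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Potential estimates, removable sets and the Wiener criterion\\ for truncated Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every nonnegative supersolution of $\Ppk(D^2u)=0$ in dimension $N$ is locally comparable to a Wolff potential with exponent $N/k$. It follows that the largest Hausdorff dimension of a removable set is exactly $N(k-2)/k$. We also identify, by a Wiener test, the bounded domains in which the singular Dirichlet problem for $\Pmk$ can be solved.
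\end{abstract}

\section{Introduction}

This paper develops the potential theory of the degenerate elliptic equation
\begin{equation}\label{eq}
\Ppk(D^2u)+f(x)=0
\end{equation}
and applies it to the singular problem
\begin{equation}\label{pb}
\left\{\begin{array}{cl}
F(D^2u)+p(x)u^{-\gamma}=0 & \text{in $\Omega$}\\
u=0 & \text{on $\partial\Omega$}
\end{array}\right.
\end{equation}
in an arbitrary bounded open set $\Omega\subset\RN$. Here $\gamma>0$, the truncated Laplacians $\Pmk(X)$ and $\Ppk(X)$ are the sums of the $k$ smallest and of the $k$ largest eigenvalues of the symmetric matrix $X$, and
\begin{equation}\label{H}\tag{H}
\text{$F$ is continuous, degenerate elliptic, and $\Pmk\leq F\leq\Ppk$.}
\end{equation}

For the Laplacian, \eqref{pb} goes back to \cite{CRT,LM}. Birindelli and Galise \cite{BG} solved it under \eqref{H} in uniformly convex domains, by means of explicit barriers. Barriers are also the main tool in the study of the maximum principle \cite{BGI} and of removable singularities \cite{CLN,AGV,HL3}. For instance, superposing translates of the radial solution $|x|^{2-k}$ shows that compact sets of Hausdorff dimension less than $k-2$ are removable. To decide how far such results can go, one needs a description of \emph{all} supersolutions. For the Laplacian this is the Riesz representation. For quasilinear equations it is the potential estimate of Kilpel\"ainen and Mal\'y \cite{KM}, and for Hessian equations that of Labutin \cite{L1}, based on \cite{TW}. All these operators have divergence structure, while $\Ppk$ has none.

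Throughout the paper $k$ is an integer with $2\leq k\leq N-1$, and
$$m=\frac Nk.$$
Solutions are continuous viscosity solutions, and $C,c$ are positive constants depending only on $N$ and $k$. We denote by $\SH(\Omega)$ the set of lower semicontinuous supersolutions $u:\Omega\to(-\infty,+\infty]$ of $\Ppk(D^2u)=0$ which are not identically $+\infty$ on any component. In the language of Harvey and Lawson \cite{HL2}, $-u$ is $k$-plurisubharmonic. For a nonnegative measure $\mu$ we consider the Wolff potential
$$
\W^\mu(x)=\int_0^1\frac{\mu(B_r(x))^{k/N}}{r^{k-2}}\,\frac{dr}{r}.
$$

\medskip
The main result is the following two-sided estimate.

\begin{theorem}\label{th1}
Let $u\in\SH(B_2)$ be nonnegative. There is a Radon measure $\mu\geq0$ on $\RN$ such that
\begin{equation}\label{wolff}
C^{-1}\W^\mu(x)\leq u(x)\leq C\,\W^\mu(x)\quad\forall x\in\overline B_1,\qquad \mu(\RN)\leq C\Big(\inf_{B_1}u\Big)^{N/k}.
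\end{equation}
If $u$ is a supersolution of \eqref{eq} with $f\geq0$ continuous, then moreover $\mu\geq c\,f^{N/k}dx$ in $B_1$.
\end{theorem}

The exponent $N/k$ is sharp, and it determines the size of removable sets. A compact set $E$ is called \emph{removable} if, for every open set $U$, every bounded solution of $\Ppk(D^2u)=0$ in $U\setminus E$ extends to a solution in $U$. For $E\subset\overline B_1$ let
$$
\capk(E)=\inf_{u\in\mathcal A(E)}\int_{B_2}u\,dx,\qquad \mathcal A(E)=\{u\in\SH(B_2):\ u\geq0,\ u\geq1\text{ on }E\}.
$$
Let $\mathcal B=C_{\alpha,q}$ be the Bessel capacity \cite{AH} with $\alpha=\frac{2m}{m+1}$ and $q=m+1$.

\begin{theorem}\label{th2}
A compact set $E\subset\overline B_1$ is removable if and only if $\capk(E)=0$. Moreover
\begin{equation}\label{capineq}
\mathcal B(E)^{k/N}\leq C\,\capk(E).
\end{equation}
Every removable set has Hausdorff dimension at most $N(k-2)/k$, and there is a removable set of exactly this dimension.
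\end{theorem}

Thus, when $k\geq3$, the condition of zero Riesz capacity in \cite{AGV,HL3} is far from necessary: the dimension of a removable set can exceed $k-2$ by the factor $N/k$.

The same capacity governs problem \eqref{pb}. For $x_0\in\partial\Omega$ put
$$E(x_0,r)=\{y\in\overline B_1:\ x_0+ry\notin\Omega\}.$$

\begin{theorem}\label{th3}
Let $\Omega$ be bounded and open, let $\gamma>0$, and let $p\in C(\Omega)$ lie between two positive constants. The following are equivalent.
\begin{itemize}
\item[a)] Problem \eqref{pb} with $F=\Pmk$ has a (unique) positive solution $u\in C(\overline\Omega)$.
\item[b)] Problem \eqref{pb} has a positive solution $u\in C(\overline\Omega)$ for some $F$ satisfying \eqref{H}.
\item[c)] $\sum_{j\geq0}\capk\big(E(x_0,2^{-j})\big)=\infty$ for every $x_0\in\partial\Omega$.
\end{itemize}
In particular they hold if $\sum_j\mathcal B(E(x_0,2^{-j}))^{k/N}=\infty$ for every $x_0\in\partial\Omega$.
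\end{theorem}

The main obstacle is the lack of a formula of integration by parts for $\Ppk$. We obtain one from an auxiliary real Monge--Amp\`ere equation. If $\psi$ is convex, the linearization of $\sigma_{N-k+1}$ at $D^2\psi$ is an operator in divergence form for which every $u\in\SH$ is a supersolution. Its trace is at least $(\det D^2\psi)^{1-k/N}$, and we are free to prescribe this determinant. The outcome is a packing inequality, Proposition \ref{packing}, from which the measure $\mu$ is constructed.

The idea of gaining integrability from a Monge--Amp\`ere equation is due to Serre \cite{S}; see also \cite{GRS}. The passage from comparison estimates to pointwise bounds follows the scheme of \cite{DM}. Intrinsic capacities were used for uniformly elliptic equations in nondivergence form in \cite{Ba,L2}.

Part of Theorems \ref{th1} and \ref{th2} can be reached by inclusion in known classes. If $u\in\SH$, then $-u$ is $\lfloor m\rfloor$-convex in the sense of \cite{TW}, and $u$ is superharmonic for the $(1+\frac{N-1}{k-1})$-Laplacian. When $k$ divides $N$, \eqref{wolff} therefore follows from \cite{L1}. In general the two inclusions give the dimension bounds $N-2\lfloor m\rfloor$ and $(N-1)\frac{k-2}{k-1}$. Neither is sharp if $k\geq3$ and $k$ does not divide $N$, in particular if $k>N/2$ and $k\geq3$. To our knowledge, Theorem \ref{th1} for $k\nmid N$, the sharpness in Theorem \ref{th2}, and Theorem \ref{th3} are new.

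Section 2 contains the model examples and the local estimates for solutions. Theorems \ref{th1}--\ref{th3} are proved in Section 3. In Section 4 the method is extended to the Monge--Amp\`ere type operator of Harvey and Lawson, for which it gives an inequality with the best constant.

\section{Examples and preliminary results}

\subsection{Examples}

\noindent\textbf{1. The fundamental solution}\\
Let $\Gamma(x)=\frac1{k-2}|x|^{2-k}$ if $k\geq3$, and $\Gamma(x)=\log\frac2{|x|}$ if $k=2$. We also write $\Gamma(r)$ for its value on $|x|=r$. For $x\neq0$ and $e=x/|x|$ we have $D^2\Gamma=|x|^{-k}(k\,e\otimes e-I)$, so $\Gamma\in\SH(\RN)$. Replacing $\Gamma$ in $B_\varepsilon$ by the tangent paraboloid gives a $C^{1,1}$ function in $\SH(\RN)$ with $\Ppk(D^2u)=-k\varepsilon^{-k}$ in $B_\varepsilon$. For $\varepsilon=1$ we call this function $\widetilde\Gamma$, so that $\widetilde\Gamma=\Gamma(1)+\frac12(1-|x|^2)$ in $B_1$.

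\bigskip
\noindent\textbf{2. Splitting a pole}\\
For small $d>0$ choose $n\geq c\,d^{-N}$ disjoint closed balls $\overline B_d(x_i)\subset B_1$. The function
$$\ell_i(x)=\widetilde\Gamma(x)-d^2\,\widetilde\Gamma\Big(\frac{x-x_i}d\Big)$$
is affine in $B_d(x_i)$, and there $\ell_i\geq\frac12\Gamma(1)$. Set
\begin{equation}\label{split}
U(x)=\ell_i(x)+d^2\,\Gamma\Big(\frac{x-x_i}d\Big)\ \text{ in $B_d(x_i)$},\qquad U=\widetilde\Gamma\ \text{ elsewhere}.
\end{equation}
The pieces match to first order, so $U\in\SH(\RN)$. This function equals $\Gamma$ outside $B_1$ and has $n$ poles of strength $d^k$. It is modelled on the coated spheres of Hashin and Shtrikman \cite{HS}.

\bigskip
\noindent\textbf{3. A ridge}\\
Write $x=(x',x'')\in\mathbb R^{k-1}\times\mathbb R^{N-k+1}$. The function $-|x''|$ solves $\Ppk(D^2u)=0$ for $x''\neq0$. It is not a subsolution on $\{x''=0\}$, where $-|x''|^2$ touches it from above. Hence a $(k-1)$-dimensional disc is not removable. If $k\geq3$ and $N$ is large, Theorem \ref{th2} gives removable sets of much higher dimension, so $\capk$ cannot be replaced there by a Hausdorff measure.

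\subsection{Preliminary results}

We write $\av v_D$ for the mean value of $v$ on $D$, and $\Delta_P$ for the Laplacian in the directions of a $k$-plane $P$. Recall that $\Ppk(X)$ is the maximum of the traces $\tr_PX$ over all $k$-planes. The following facts are standard; see \cite{HL1,HL2,HL4,CIL}.
\begin{itemize}
\item[(P1)] A function belongs to $\SH$ if and only if it is superharmonic and $\Delta_Pu\leq0$ in distributions for all $P$. An $L^1_{\rm loc}$ function with the latter property agrees a.e.\ with a unique element of $\SH$. The class $\SH$ is a convex cone, stable under minima and under locally integrable increasing limits. The radial mollifications $u_\varepsilon$ of $u\in\SH$ belong to $\SH$ and increase to $u$ as $\varepsilon\downarrow0$.
\item[(P2)] The comparison principle holds in bounded open sets for $\mathcal P_k^\pm(D^2u)={\rm const}$. The Dirichlet problem for $\Ppk(D^2u)=0$ in a ball is solvable for all continuous data.
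\item[(P3)] If $u\geq0$ is superharmonic in $B_{2r}$, then $\av u_{B_{2r}}\leq C\inf_{\overline B_r}u$.
\end{itemize}

The potential $\W^\mu$ is the one associated with $\mathcal B$, since $\alpha q=2m\leq N$ and $(N-2m)/m=k-2$. We take the next statement from \cite[Proposition 6.3.12 and Theorem 5.1.13]{AH}. In it $\mathcal H^s_\infty$ denotes the Hausdorff content.

\begin{theorem}[\textbf{Bessel capacity}]\label{bessel}
For all $t>0$ one has $\mathcal B(\{\W^\mu>t\})\leq Ct^{-m}\mu(\RN)$. If $s>N-2m=N(k-2)/k$, there is $C_s$ such that $\mathcal H^s_\infty(E)\leq C_s\,\mathcal B(E)$ for all compact $E\subset\overline B_1$.
\end{theorem}

Interior Lipschitz regularity for truncated Laplacians was recently obtained in \cite{Lip}. We only need a H\"older estimate, in a quantitative form, and include a proof by the method of Ishii and Lions \cite{IL}.

\begin{lemma}[\textbf{H\"older estimate}]\label{holder}
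Let $h\in L^1(B_r)$ solve $\Ppk(D^2h)=0$ in $B_r$. Then
$$\sup_{B_{r/2}}|h|+r^{1/2}[h]_{C^{0,1/2}(B_{r/2})}\leq C\av{|h|}_{B_r}.$$
\end{lemma}

\begin{proof}
We may assume $r=1$ and $h\in C(\overline B_1)$. We first show that
\begin{equation}\label{h0}
|h(x)-h(0)|\leq C|x|^{1/2}\sup_{B_1}|h|.
\end{equation}
Let $|h|\leq1$. It is enough to find $K=K(N,k)$ such that
$$h(x)-h(y)-K|x-y|^{1/2}-3|x|^2-3|y|^2\leq0\quad\text{on }\overline B_1\times\overline B_1.$$
Suppose this fails for a sequence of solutions and of constants $K\to\infty$. The maximum is then attained at an interior point with $x\neq y$. Put $s=K|x-y|^{-3/2}\to\infty$ and $e=(x-y)/|x-y|$. The theorem on sums \cite[Theorem 3.2]{CIL}, with parameter $1/s$, gives matrices $X,Y$ of norm at most $Cs$ such that $\Ppk(X)\geq-6k$, $\Ppk(Y)\leq6k$ and
$$X\xi\cdot\xi-Y\eta\cdot\eta\leq s\,Z(\xi-\eta)\cdot(\xi-\eta)\quad\forall\xi,\eta\in\RN,\qquad Z=I-\tfrac98\,e\otimes e.$$
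Dividing by $s$ and passing to a subsequence, we find $X,Y,e$ with $\Ppk(X)\geq0\geq\Ppk(Y)$ and
$$G(\xi,\eta):=Z(\xi-\eta)\cdot(\xi-\eta)-X\xi\cdot\xi+Y\eta\cdot\eta\geq0.$$
In particular $X\leq Y$. If $\tr_PX=\Ppk(X)$, then $0\leq\tr_PX\leq\tr_PY\leq0$, so $G(\xi,\xi)=0$ for $\xi\in P$. At these points the gradient of $G$ vanishes, which gives $Y\xi=0$. Thus $\dim\ker Y\geq k$, and $\Ppk(Y)\leq0$ forces $Y\leq0$. But then $G(0,e)\leq-\frac18$, a contradiction.

Now let $M=\sup_{B_1}(1-|x|)^N|h(x)|$. Apply \eqref{h0} in $B_\rho(x)$, with $\rho=(1-|x|)/2$, and average over $B_{\sigma\rho}(x)$. This yields $M\leq C\sigma^{-N}\|h\|_{L^1}+C\sigma^{1/2}M$ for $0<\sigma<1$. Taking $\sigma$ small we get $M\leq C\|h\|_{L^1}$, and \eqref{h0} completes the proof.
\end{proof}

Let $u\in\SH$ near the closure of a ball $D$ of radius $r$. If $u$ is smooth, let $u^D$ be equal to $u$ outside $D$ and, in $D$, to the solution of $\Ppk(D^2h)=0$ with boundary values $u$. Then $u^D\in\SH$ and $u^D\leq u$. In general let $u^D$ be the increasing limit of $(u_\varepsilon)^D$. By (P1) and Lemma \ref{holder}, $u^D$ belongs to $\SH$, is a solution in $D$, satisfies $u^D\leq u$, and equals $u$ outside $D$. We define
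$$
\df_u(D)=\av{u-u^D}_D,\qquad \tau_u(D)=r^{k-2}\,\df_u(D).
$$
By monotone convergence, $\df_{u_\varepsilon}(D)\to\df_u(D)$. If $\Ppk(D^2u)\leq-a\leq0$ near $\overline D$ and $x_0$ is the center of $D$, comparison gives $u-u^D\geq\frac a{2k}(r^2-|x-x_0|^2)$. Hence in this case
\begin{equation}\label{lowdef}
\tau_u(D)^m\geq c\,a^m|D|.
\end{equation}

\begin{lemma}[\textbf{Growth of mean values}]\label{growth}
There is a number $\theta\in\{\frac12,\frac14,\frac18,\dots\}$, depending only on $N,k$, with the following property. If $u\in\SH$ near $\overline B_r(x)$ and $D_j=B_{\theta^jr}(x)$, then for every $n\geq1$
$$\av u_{D_n}\leq C\av{|u|}_{D_0}+C\sum_{j=0}^{n-1}\df_u(D_j).$$
\end{lemma}

\begin{proof}
Let $A_j=\av u_{D_j}$, $\Phi_j=\av{|u-A_j|}_{D_j}$ and $h=u^{D_j}$. Applying Lemma \ref{holder} to $h-A_j$ we get
$$
\Phi_{j+1}\leq2\av{|u-h(x)|}_{D_{j+1}}\leq2\theta^{-N}\df_u(D_j)+C\theta^{1/2}\big(\Phi_j+\df_u(D_j)\big).
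$$
Fix $\theta$ with $C\theta^{1/2}\leq\frac12$. Then $\sum_{j<n}\Phi_j\leq2\Phi_0+C\sum_{j<n}\df_u(D_j)$. It remains to note that $A_{j+1}-A_j\leq\theta^{-N}\Phi_j$ and $\Phi_0\leq2\av{|u|}_{D_0}$.
\end{proof}

\section{Proofs}

Let $\sigma_j$ be the $j$-th elementary symmetric function of the eigenvalues. To a smooth function $\psi$ with $D^2\psi>0$ we associate
$$
T^{ij}=\frac{\partial\sigma_{N-k+1}}{\partial X_{ij}}(D^2\psi),\qquad L_\psi v=\tr(TD^2v).
$$
The matrix $T$ is positive definite and its rows are divergence free \cite{R}, so $L_\psi v={\rm div}(TDv)$. Let $e_1,\dots,e_N$ be orthonormal eigenvectors of $D^2\psi$ at a point, with eigenvalues $\lambda_i$. For $J\subset\{1,\dots,N\}$ put $\lambda^J=\prod_{i\notin J}\lambda_i$. Then
\begin{equation}\label{T}
\tr(TX)=\sum_{|J|=k}\lambda^J\sum_{i\in J}Xe_i\cdot e_i .
\end{equation}
Consequently, by the inequality between arithmetic and geometric means,
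\begin{equation}\label{Tprop}
L_\psi v\leq\sigma_{N-k}(D^2\psi)\,\Ppk(D^2v),\qquad \tr\,T=k\,\sigma_{N-k}(D^2\psi)\geq(\det D^2\psi)^{1-1/m}.
\end{equation}

\begin{lemma}\label{MA}
Let $g\in C^\infty(\overline B_{3R})$ be positive. There is $\psi\in C^\infty(\overline B_{3R})$ with $D^2\psi>0$ and $\det D^2\psi=g$ in $B_R$ such that, for every nonnegative $u\in C^2(B_{3R})\cap\SH(B_{3R})$, we have $L_\psi u\leq0$ and
$$
\int_{B_R}(-L_\psi u)\,dx\leq C\Big(\int_{B_{3R}}g\,dx\Big)^{1-1/m}R^{k-2}\av u_{B_{3R}}.
$$
\end{lemma}

\begin{proof}
By \cite{CNS} there is a uniformly convex $\phi\in C^\infty(\overline B_{3R})$ with $\det D^2\phi=g$ and $\phi=0$ on $\partial B_{3R}$. Alexandrov's maximum principle gives $-M\leq\phi\leq0$, where $M=CR(\int g)^{1/N}$.

We modify $\phi$ near the boundary, as in the usual proof of the Chern--Levine--Nirenberg inequalities. Let $\phi_0=M(|x|^2/R^2-3)$. Let $\chi$ be smooth and convex with $\chi(t)=t^+$ for $|t|\geq M$, and set $\psi=\phi_0+\chi(\phi-\phi_0)$. Then
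$$D^2\psi\geq\chi'D^2\phi+(1-\chi')D^2\phi_0>0.$$
Moreover $\psi=\phi$ in $B_R$ and $\psi=\phi_0$ for $|x|\geq2R$. In the latter region $L_\psi=c(M/R^2)^{N-k}\Delta$.

By \eqref{Tprop}, $L_\psi u\leq0$. Take $0\leq\zeta\in C_c^\infty(B_{3R})$ with $\zeta=1$ in $B_{2R}$ and $|\Delta\zeta|\leq CR^{-2}$. Since $L_\psi$ is formally self-adjoint,
$$
\int_{B_R}(-L_\psi u)\leq-\int\zeta L_\psi u=-\int u\,L_\psi\zeta\leq C\Big(\frac M{R^2}\Big)^{N-k}R^{N-2}\av u_{B_{3R}}.
$$
Inserting the value of $M$ gives the claim.
\end{proof}

\begin{proposition}[\textbf{Packing inequality}]\label{packing}
Let $u\in\SH(B_{4R})$ be nonnegative and let $D_1,\dots,D_n\subset B_R$ be disjoint balls of arbitrary radii. Then
$$\Big(\sum_{i=1}^n\tau_u(D_i)^m\Big)^{1/m}\leq CR^{k-2}\av u_{B_{3R}}.$$
\end{proposition}

\begin{proof}
By mollification we may assume that $u$ is smooth near $\overline B_{3R}$. Write $D_i=B_{r_i}(x_i)$, $\tau_i=\tau_u(D_i)$ and $S=\sum\tau_i^m$. We discard the balls with $\tau_i=0$. Choose a smooth $g>0$ with $g\geq\tau_i^m/|D_i|$ on $D_i$ and $\int_{B_{3R}}g\leq2S$. Let $L=L_\psi$ be given by Lemma \ref{MA}. By \eqref{Tprop},
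$$\tr\,T\geq w_i:=c\,\tau_i^{m-1}r_i^{k-N}\quad\text{in $D_i$}.$$

Fix $i$ and solve the two linear, uniformly elliptic problems
$$
Lv=0\ \text{ in $D_i$},\quad v=u\ \text{ on $\partial D_i$};\qquad\qquad L\eta=-1\ \text{ in $D_i$},\quad\eta=0\ \text{ on $\partial D_i$}.
$$
By \eqref{Tprop}, $\Ppk(D^2v)\geq0$, hence $v\leq u^{D_i}$. Comparison with $(r_i^2-|x-x_i|^2)/(2w_i)$ gives $0\leq\eta\leq r_i^2/(2w_i)$. Therefore
$$
|D_i|\,r_i^{2-k}\tau_i=\int_{D_i}(u-u^{D_i})\leq\int_{D_i}(u-v)(-L\eta)=\int_{D_i}\eta\,(-Lu)\leq\frac{r_i^2}{2w_i}\int_{D_i}(-Lu).
$$
The powers of $r_i$ cancel, and we are left with $\tau_i^m\leq C\int_{D_i}(-Lu)$. Summing over $i$ and using Lemma \ref{MA}, we conclude that $S\leq CS^{1-1/m}R^{k-2}\av u_{B_{3R}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\iota=\av u_{B_2}$. By (P3), $\iota\leq C\inf_{\overline B_1}u$. Put $\Lambda=13\sqrt N$, and let $\delta$ be the largest power of $2$ with $8\Lambda\delta\leq1$.

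We use the $3^N$ shifted dyadic systems
$$\big\{2^{-j}\big([0,1)^N+z+(-1)^ja\big):\ j\in\mathbb Z,\ z\in\mathbb Z^N\big\},\qquad a\in\{0,\tfrac13,\tfrac23\}^N.$$
Every ball of radius $r$ lies in a cube of one of these systems with side at most $12r$. In each system we keep only the cubes of side $\delta$ that meet $\overline B_1$, called top cubes, and their descendants.

\medskip\noindent\emph{Construction of the measure.}
For a cube $Q$ let $\nu(Q)$ be the supremum of $\sum\tau_u(D_i)^m$ over finite families of disjoint balls $D_i\subset Q$. Clearly $\nu(Q)$ is at least the sum of $\nu$ over the children of $Q$.

For $x\in\overline B_1$ and dyadic $\ell\leq\delta$ put
$$\omega_x(\ell)=\inf_{B_{2\Lambda\ell}(x)}u-\inf_{B_{4\Lambda\ell}(x)}u.$$
If $Q$ has side $\ell$ and ${\rm dist}(x,Q)\leq\ell$, then $Q\subset B_{\Lambda\ell}(x)$. Proposition \ref{packing} and (P3), applied to $u-\inf_{B_{4\Lambda\ell}(x)}u$, give
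\begin{equation}\label{nu}
\nu(Q)^{1/m}\leq C\ell^{k-2}\omega_x(\ell).
\end{equation}
Since $\omega_x(\delta)\leq C\iota$, top cubes satisfy $\nu(Q)\leq C\iota^m$.

Fix one system. Set $\hat\mu(Q)=\nu(Q)$ for top cubes. For a child $Q'$ of $Q$ set
$$
\hat\mu(Q')=\nu(Q')+2^{-N}\Big(\hat\mu(Q)-\sum_{Q''\text{ child of }Q}\nu(Q'')\Big).
$$
By induction, $\hat\mu(Q)$ is the sum of $\hat\mu$ over the children of $Q$, and
\begin{equation}\label{hatmu}
\nu(Q')\leq\hat\mu(Q')\leq\nu(Q')+2^{-N}\hat\mu(Q).
\end{equation}
Spread the mass $\hat\mu(Q)$ uniformly over each cube $Q$ of side $2^{-j}$, and let $\mu_a$ be a weak limit of these measures along a subsequence $j\to\infty$. Then $\mu_a(\overline Q)\geq\nu(Q)$ for every cube. Also, $\mu_a(B_\ell(x))$ is at most the sum of $\hat\mu(Q)$ over the cubes of side $\ell$ that meet $B_\ell(x)$, and there are at most $3^N$ of these. We define
$$\mu=\sum_a\mu_a+\iota^m\mathbf 1_{B_2}\,dx.$$
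Then $\mu(\RN)\leq C\iota^m$, which is the last inequality in \eqref{wolff}.

\medskip\noindent\emph{The lower bound for $u$.}
Let $x\in\overline B_1$. We iterate \eqref{hatmu} along the ancestors of the cubes meeting $B_\ell(x)$ and use \eqref{nu}. Since $t\mapsto t^{1/m}$ is subadditive and $N/m=k$, we get
$$
\ell^{2-k}\mu_a(B_\ell(x))^{1/m}\leq C\ell^{2-k}\sum_{\ell\leq\ell'\leq\delta}\Big(\frac\ell{\ell'}\Big)^k(\ell')^{k-2}\omega_x(\ell')=C\sum_{\ell\leq\ell'\leq\delta}\Big(\frac\ell{\ell'}\Big)^2\omega_x(\ell'),
$$
where $\ell'$ runs over dyadic values. The series $\sum_{\ell'}\omega_x(\ell')$ telescopes and is at most $u(x)$. Summing over dyadic $\ell\leq\delta$, and using the bound on the total mass for larger radii, we obtain $\W^\mu(x)\leq C(u(x)+\iota)\leq Cu(x)$.

\medskip\noindent\emph{The upper bound for $u$.}
Let $x\in\overline B_1$ and $r\leq r_0=\delta/12$. The ball $B_r(x)$ lies in one of our cubes $Q$ with $\overline Q\subset B_{\Lambda r}(x)$. Hence $\tau_u(B_r(x))^m\leq\nu(Q)\leq\mu(B_{\Lambda r}(x))$, that is
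\begin{equation}\label{defmu}
\df_u(B_r(x))\leq r^{2-k}\mu(B_{\Lambda r}(x))^{1/m}.
\end{equation}
As $u$ is superharmonic, its mean values on $B_r(x)$ tend to $u(x)$ when $r\to0$. Lemma \ref{growth} and \eqref{defmu} now give
$$u(x)\leq C\iota+C\sum_{j\geq0}\df_u(B_{\theta^jr_0}(x))\leq C\iota+C\,\W^\mu(x).$$
The last term in the definition of $\mu$ ensures that $\iota\leq C\,\W^\mu(x)$, and \eqref{wolff} follows.

\medskip
Finally, let $u$ be a supersolution of \eqref{eq}. Divide a cube $Q$ into small equal cubes and apply \eqref{lowdef} to the inscribed balls. Since $f$ is continuous, we get $\hat\mu(Q)\geq\nu(Q)\geq c\int_Qf^m$. This holds for all our cubes, so $\mu\geq c\,f^mdx$ in $B_1$.
\end{proof}

Two consequences are worth recording.

\begin{corollary}\label{cor}
Let $u\in\SH(B_2)$ be nonnegative.
\begin{itemize}
\item[a)] If $u$ is a supersolution of \eqref{eq} with $f\geq0$ continuous, then $\|f\|_{L^{N/k}(B_1)}\leq C\inf_{B_1}u$.
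\item[b)] If $x_i\in B_1$ are distinct and $u\geq a_i\Gamma(\cdot-x_i)$ near $x_i$, with $a_i>0$, then $\sum_ia_i^{N/k}\leq C(\inf_{B_1}u)^{N/k}$.
\end{itemize}
\end{corollary}

\begin{proof}
Part a) is immediate from Theorem \ref{th1}. For b), Lemma \ref{growth} and \eqref{defmu} give, along $r=\theta^nr_0\to0$,
$$a_i\Gamma(r)\leq\av u_{B_r(x_i)}\leq C\big(\mu(\{x_i\})^{1/m}+o(1)\big)\Gamma(r).$$
Thus $a_i^m\leq C\mu(\{x_i\})$, and we sum over $i$.
\end{proof}

\begin{remark}\rm
By Example 1 the exponent $N/k$ cannot be increased in a), and by Example 2 it cannot be decreased in b). Part b) is a quantitative form of the theorem of Harvey and Lawson \cite{HL5} that points of high density form a discrete set.
\end{remark}

The remaining proofs use the equilibrium potential of a compact set.

\begin{lemma}\label{equil}
Let $E\subset\overline B_1$ be compact. There are $u_j\in\mathcal A(E)$ converging in $L^1(B_2)$ to a function $H\in\SH(B_2)$ such that:
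\begin{itemize}
\item[a)] $0\leq H\leq\frac13(4-|x|^2)$ and $\int_{B_2}H=\capk(E)$;
\item[b)] if $D\Subset B_2$ is a ball, $w\in\SH$ near $\overline D$, $w\geq0$, and $w\geq1$ on $E\cap D$, then $\limsup_j\df_{u_j}(D)\leq\av w_D$;
\item[c)] $H$ solves $\Ppk(D^2H)=0$ in $B_2\setminus E$.
\end{itemize}
\end{lemma}

\begin{proof}
The class $\mathcal A(E)$ is stable under minima and contains $\frac13(4-|x|^2)$. So we can take a decreasing minimizing sequence below this function, and a) follows from (P1).

For b), note that $v_j=\min(u_j,u_j^D+w)$ equals $u_j$ outside $D$. Extended by $u_j$, it belongs to $\mathcal A(E)$. Hence $\int(u_j-v_j)\to0$, while $u_j-u_j^D\leq w+(u_j-v_j)$ in $D$.

If $D\cap E=\emptyset$ we can take $w=0$. Then the solutions $u_j^D$ converge to $H$ in $L^1(D)$, and locally uniformly by Lemma \ref{holder}. This proves c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
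Suppose $E$ is removable. Then $H|_{B_2\setminus E}$ extends to a solution in $B_2$ that vanishes on $\partial B_2$. By comparison $H=0$ in $B_2\setminus E$. Since $H\geq0$ is superharmonic, $H\equiv0$ and $\capk(E)=0$.

Conversely, let $\capk(E)=0$. Adding up elements of $\mathcal A(E)$ with summable integrals, we find a nonnegative $w\in\SH(B_2)$ with $w=+\infty$ on $E$. In particular $|E|=0$. Let $u$ be a bounded solution in $U\setminus E$; we may assume $U\subset B_2$. For $t>0$ the function $u+tw$, set equal to $+\infty$ on $E$, belongs to $\SH(U)$. Letting $t\to0$ in (P1), we see that $u$ has a bounded extension $\tilde u\in\SH(U)$.

Fix a ball $D\Subset U$ and $t>0$. For small $\varepsilon$ we have $tw_\varepsilon\geq2\sup|u|$ in a fixed neighborhood $O$ of $E\cap\overline D$, and $\tilde u_\varepsilon\geq u-t$ on $\partial D\setminus O$. The function $u-tw_\varepsilon$ is a subsolution in $D\setminus E$. Comparison therefore gives $u-tw_\varepsilon\leq(\tilde u_\varepsilon)^D+t$ in $D\setminus E$. Letting $\varepsilon\to0$ and then $t\to0$, we get $u\leq\tilde u^D\leq\tilde u=u$ a.e.\ in $D$. Hence $\tilde u=\tilde u^D$ is a solution in $D$, and $E$ is removable.

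\medskip
To prove \eqref{capineq}, let $u\in\mathcal A(E)$ and let $\mu$ be given by Theorem \ref{th1}. Then $\W^\mu\geq C^{-1}$ on $E$, so Theorem \ref{bessel} yields $\mathcal B(E)\leq C\mu(\RN)\leq C(\int_{B_2}u)^m$. If $E$ is removable, the same theorem gives $\mathcal H^s_\infty(E)=0$ for all $s>N(k-2)/k$.

\medskip
It remains to construct a large removable set. Points have zero capacity, by Example 1, and this settles the case $k=2$. Let $k\geq3$. With the notation of Example 2, put
$$\rho=d^{k/(k-2)}<d,\qquad S_i(x)=x_i+\rho x.$$
Let $E_d\subset\overline B_1$ be the self-similar compact set with $E_d=\bigcup_iS_i(E_d)$. The balls $S_i(\overline B_1)$ are disjoint, so by \cite{Hu}
$$\dim E_d=\frac{\log n}{\log(1/\rho)}\longrightarrow\frac{N(k-2)}k\qquad\text{as }d\to0.$$
Define $U_0=\Gamma$ and
$$U_{j+1}=\ell_i+U_j\circ S_i^{-1}\ \text{ in $B_d(x_i)$},\qquad U_{j+1}=\widetilde\Gamma\ \text{ elsewhere}.$$
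By the choice of $\rho$ we have $\Gamma(S_i^{-1}x)=d^2\Gamma((x-x_i)/d)$. So if $U_j=\Gamma$ outside $B_1$, then $U_{j+1}$ coincides with the function \eqref{split} outside the balls $B_\rho(x_i)$. By induction, $U_j\in\SH(\RN)$, $U_j\geq0$, and $U_j=\Gamma$ outside $B_1$. By (P3), the sequence $U_j$ is bounded in $L^1_{\rm loc}(\RN)$. On the other hand $\ell_i\geq\frac12\Gamma(1)$ implies $U_j\geq\frac j2\Gamma(1)$ on $E_d$. Therefore
\begin{equation}\label{null}
\capk\big(S(E_d)\cap\overline B_1\big)=0\quad\text{for every similarity $S$}.
\end{equation}
Since $\SH$ is stable under integrable sums, $\capk$ is countably subadditive. If $d_l\to0$, the compact set $\{0\}\cup\bigcup_{l\geq1}2^{-l}E_{d_l}$ thus has zero capacity and dimension $N(k-2)/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Clearly a) implies b), and the last assertion follows from \eqref{capineq}. We write $\kappa(r)=\capk(E(x_0,r))$.

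\medskip\noindent\emph{c) implies a).}
Let $\mathcal V$ be the set of upper semicontinuous functions $v$ on $\overline\Omega$ with $\Pmk(D^2v)\geq-1$ in $\Omega$ and $v\leq0$ on $\partial\Omega$. It contains $0$, and it is uniformly bounded above by comparison with a paraboloid. For $v\in\mathcal V$ the function $v^+$, extended by zero, satisfies the same differential inequality in $\RN$.

Fix $x_0\in\partial\Omega$ and let $M(r)=\sup_{B_r(x_0)}v^+$. The function
$$w=M(2r)-v^++\frac{4r^2-|x-x_0|^2}{2k}$$
is nonnegative, belongs to $\SH(B_{2r}(x_0))$, and is at least $M(2r)$ on $\overline B_r(x_0)\setminus\Omega$. By the definition of capacity and (P3),
$$M(2r)\,\kappa(r)\leq r^{-N}\int_{B_{2r}(x_0)}w\leq C\inf_{B_r(x_0)}w\leq C\big(M(2r)-M(r)+r^2\big).$$
Thus $M(r)\leq(1-c\kappa(r))M(2r)+r^2$, where we may assume $c\kappa\leq\frac12$. By c), $M(2^{-j})\to0$ uniformly in $v\in\mathcal V$.

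Perron's method and (P2) now show that $z=\sup_{\mathcal V}v$ is continuous in $\overline\Omega$, vanishes on $\partial\Omega$, and solves $\Pmk(D^2z)=-1$. Comparison in inscribed balls gives $z>0$ in $\Omega$. For small $\varepsilon>0$ the function $\varepsilon z$ is a subsolution of \eqref{pb} with $F=\Pmk$. The function $\big((1+\gamma)(\sup p)\,z\big)^{1/(1+\gamma)}$ is a supersolution, by the concavity of the power. Both vanish on $\partial\Omega$. The comparison principle for \eqref{pb}, see \cite[Theorem 2.1]{BG}, and Perron's method give a).

\medskip\noindent\emph{b) implies c).}
By \eqref{H}, a positive multiple $z$ of the solution satisfies $\Pmk(D^2z)\leq-1$ in $\Omega$. We extend $z$ by zero. Suppose that the series converges at $x_0$. After a translation and a dyadic dilation we may assume that $x_0=0$ and $\sum_{i\geq0}\kappa(2^{-i})\leq\varepsilon$, with $\varepsilon$ as small as we wish.

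Let $u_j$ and $H$ be given by Lemma \ref{equil} for $E=\overline B_1\setminus\Omega$. Using rescaled elements of $\mathcal A(E(0,r))$ in part b) of that lemma, we find $\limsup_j\df_{u_j}(B_r)\leq C\kappa(r)$ for $r\leq1$. Apply Lemma \ref{growth} to $u_j$, let $j\to\infty$, and then let $n\to\infty$. This gives
\begin{equation}\label{small}
H(0)\leq C\kappa(1)+C\sum_{i\geq0}\kappa(\theta^i)\leq C\varepsilon.
\end{equation}
On the other hand, $1-u_j$ is a subsolution and $2kz+|x|^2$ is a supersolution of $\Pmk(D^2v)=0$ in $\Omega\cap B_1$. We have $1-u_j\leq2kz+|x|^2$ on $E$ and on $\partial B_1$, hence in all of $B_1$. Therefore $1-H\leq2kz+|x|^2$ a.e.\ in $B_1$. Averaging over $B_r$ and letting $r\to0$, we obtain $H(0)\geq1$. For small $\varepsilon$ this contradicts \eqref{small}.
\end{proof}

\begin{remark}\rm
Suppose that $\liminf_{r\to0}\mathcal H^s_\infty(E(x_0,r))>0$ at every boundary point. If $s>N(k-2)/k$, Theorems \ref{bessel} and \ref{th3} show that \eqref{pb} is solvable for $F=\Pmk$. This threshold is optimal. Indeed, if $0<s<N(k-2)/k$ and $d$ is small, then $\Omega=B_2\setminus E_d$ satisfies the assumption by self-similarity. However, by \eqref{null}, problem \eqref{pb} has no solution in this domain for any $F$ satisfying \eqref{H}.
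\end{remark}

\section{Generalizations}

The gain of integrability in Corollary \ref{cor} holds for a larger quantity than the truncated Laplacian. For $\Pmk(X)\geq0$ consider the operator of Harvey and Lawson \cite{HL1,HL2}, normalized to be homogeneous of degree one:
$$
\mathcal M_k(X)=\prod_{|J|=k}\Big(\sum_{i\in J}\lambda_i(X)\Big)^{1/\binom Nk}\ \geq\ \Pmk(X).
$$

\begin{theorem}\label{th4}
\begin{itemize}
\item[a)] If $u\in C^2(B_2)\cap\SH(B_2)$ is nonnegative, then
$$\|\mathcal M_k(-D^2u)\|_{L^{N/k}(B_1)}\leq C\inf_{B_1}u.$$
\item[b)] If $v\in C^2(\RN)$, $\Pmk(D^2v)\geq0$, and $v-\frac12|x|^2$ is $\mathbb Z^N$-periodic, then
$$\|\mathcal M_k(D^2v)\|_{L^{N/k}([0,1]^N)}\leq k,$$
with equality for $v=\frac12|x|^2$.
\end{itemize}
\end{theorem}

For $k=N-1$, part b) is Serre's inequality \cite{S} for the divergence free tensor $(\Delta v)I-D^2v$.

\begin{proof}
Let $\Pmk(X)\geq0$. The derivation induced by $X$ on $\Lambda^k\RN$ is symmetric and nonnegative, with eigenvalues $\sum_{i\in J}\lambda_i(X)$. Its diagonal entries, in the basis induced by an orthonormal frame $(e_i)$, are $\sum_{i\in J}Xe_i\cdot e_i$. Applying to \eqref{T} the inequality between arithmetic and geometric means, and then Hadamard's determinant inequality, we obtain
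\begin{equation}\label{had}
\tr(TX)\geq\binom Nk(\det D^2\psi)^{1-1/m}\mathcal M_k(X).
\end{equation}

For a), let $x\in B_1$ and $R=\frac14$. By \eqref{had}, Lemma \ref{MA} and (P3), every smooth $g>0$ satisfies
$$\int_{B_R(x)}g^{1-1/m}\mathcal M_k(-D^2u)\leq C\Big(\int_{B_{3R}(x)}g\Big)^{1-1/m}\inf_{B_1}u.$$
Let $g$ tend to $\mathcal M_k(-D^2u)^m\mathbf 1_{B_R(x)}$ in $L^1$, and cover $B_1$ by finitely many such balls.

For b), let $g$ be smooth, positive and periodic, with mean value one. By \cite{Li} there is a smooth convex $\psi$ such that $\det D^2\psi=g$ and $\psi-\frac12|x|^2$ is periodic. Since $T$ is periodic and divergence free, and $\sigma_{N-k}$ is a null Lagrangian,
$$\int_{[0,1]^N}\tr(TD^2v)=\int_{[0,1]^N}\tr\,T=k\int_{[0,1]^N}\sigma_{N-k}(D^2\psi)=k\binom Nk.$$
By \eqref{had}, $\int_{[0,1]^N}g^{1-1/m}\mathcal M_k(D^2v)\leq k$. The supremum of the left hand side over all such $g$ is the $L^m$ norm of $\mathcal M_k(D^2v)$.
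\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AH} D.R. Adams, L.I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.

\bibitem{AGV} M.E. Amendola, G. Galise, A. Vitolo, Riesz capacity, maximum principle, and removable sets of fully nonlinear second-order elliptic operators, \emph{Differential Integral Equations} 26 (2013).

\bibitem{Ba} P. Bauman, A Wiener test for nondivergence structure, second-order elliptic equations, \emph{Indiana Univ. Math. J.} 34 (1985).

\bibitem{BG} I. Birindelli, G. Galise, The Dirichlet problem for fully nonlinear degenerate elliptic equations with a singular nonlinearity, \emph{Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{BGI} I. Birindelli, G. Galise, H. Ishii, A family of degenerate elliptic operators: maximum principle and its consequences, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem{CLN} L. Caffarelli, Y.Y. Li, L. Nirenberg, Some remarks on singular solutions of nonlinear elliptic equations I, \emph{J. Fixed Point Theory Appl.} 5 (2009).

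\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations I. Monge--Amp\`ere equation, \emph{Comm. Pure Appl. Math.} 37 (1984).

\bibitem{CIL} M.G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{CRT} M.G. Crandall, P.H. Rabinowitz, L. Tartar, On a Dirichlet problem with a singular nonlinearity, \emph{Comm. Partial Differential Equations} 2 (1977).

\bibitem{DM} F. Duzaar, G. Mingione, Gradient estimates via non-linear potentials, \emph{Amer. J. Math.} 133 (2011).

\bibitem{GRS} A. Guerra, B. Rai\c t\u a, M. Schrecker, Compensation phenomena for concentration effects via nonlinear elliptic estimates, \emph{Ars Inven. Anal.} (2024).

\bibitem{HL1} F.R. Harvey, H.B. Lawson, Dirichlet duality and the nonlinear Dirichlet problem, \emph{Comm. Pure Appl. Math.} 62 (2009).

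\bibitem{HL2} F.R. Harvey, H.B. Lawson, $p$-convexity, $p$-plurisubharmonicity and the Levi problem, \emph{Indiana Univ. Math. J.} 62 (2013).

\bibitem{HL4} F.R. Harvey, H.B. Lawson, The equivalence of viscosity and distributional subsolutions for convex subequations, \emph{Bull. Braz. Math. Soc.} 44 (2013).

\bibitem{HL3} F.R. Harvey, H.B. Lawson, Removable singularities for nonlinear subequations, \emph{Indiana Univ. Math. J.} 63 (2014).

\bibitem{HL5} F.R. Harvey, H.B. Lawson, Tangents to subsolutions: existence and uniqueness, Part I, \emph{Ann. Fac. Sci. Toulouse Math.} 27 (2018).

\bibitem{HS} Z. Hashin, S. Shtrikman, A variational approach to the theory of the effective magnetic permeability of multiphase materials, \emph{J. Appl. Phys.} 33 (1962).

\bibitem{Hu} J.E. Hutchinson, Fractals and self-similarity, \emph{Indiana Univ. Math. J.} 30 (1981).

\bibitem{IL} H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990).

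\bibitem{KM} T. Kilpel\"ainen, J. Mal\'y, The Wiener test and potential estimates for quasilinear elliptic equations, \emph{Acta Math.} 172 (1994).

\bibitem{L2} D.A. Labutin, Removable singularities for fully nonlinear elliptic equations, \emph{Arch. Ration. Mech. Anal.} 155 (2000).

\bibitem{L1} D.A. Labutin, Potential estimates for a class of fully nonlinear elliptic equations, \emph{Duke Math. J.} 111 (2002).

\bibitem{LM} A.C. Lazer, P.J. McKenna, On a singular nonlinear elliptic boundary-value problem, \emph{Proc. Amer. Math. Soc.} 111 (1991).

\bibitem{Li} Y.Y. Li, Some existence results for fully nonlinear elliptic equations of Monge--Amp\`ere type, \emph{Comm. Pure Appl. Math.} 43 (1990).

\bibitem{R} R.C. Reilly, On the Hessian of a function and the curvatures of its graph, \emph{Michigan Math. J.} 20 (1973).

\bibitem{S} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

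\bibitem{TW} N.S. Trudinger, X.-J. Wang, Hessian measures II, \emph{Ann. of Math.} 150 (1999).

\bibitem{Lip} \emph{Interior Lipschitz estimates for a class of degenerate elliptic equations}, preprint, arXiv:2612.08925 (2026).

\end{thebibliography}

\end{document}
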